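\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathbb H}
\newcommand{\fc}{\mathfrak c}
\newcommand{\E}{\mathcal E}

\title[Quadrilinear and Toric Shalika Periods]{On Quadrilinear Periods and Toric Shalika Periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be a quaternion division algebra over a number field. The trilinear period on $D^\times$ and the Shalika period on $GL_2(D)$ both have global obstructions given by $L$-functions. We show that, just beyond the range of multiplicity one, such obstructions disappear. Under a condition on central characters, and away from certain dihedral cases, the period of a product of four or more automorphic representations of $D^\times$ is nonzero if and only if local invariant forms exist at the places where $D$ ramifies. For representations of $GL_2(D)$ of general type, we prove the same principle for the Shalika period with $D^\times$ replaced by any maximal torus. Both results rest on a nonvanishing theorem, with prescribed local root numbers, for $PGL_2$-twists of orthogonal $L$-functions of degree $8$.
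\end{abstract}

\maketitle

\section{\bf Introduction}

Let $D$ be a quaternion division algebra over a number field $F$, with reduced norm $\N$ and set of ramified places $\Sigma_D$. Put $\epsilon(D_v)=-1$ for $v\in\Sigma_D$ and $\epsilon(D_v)=1$ otherwise. We write $\A$ for the adeles of $F$, set $[G]=G(F)\backslash G(\A)$, and fix a nontrivial character $\psi$ of $F\backslash\A$.

Let $\pi_1,\dots,\pi_r$ be infinite dimensional irreducible unitary automorphic representations of $D^\times$ whose central characters $\omega_i$ have trivial product. Their product period is the linear form
\[ \mathcal P: f_1\otimes\cdots\otimes f_r\longmapsto\int_{[PD^\times]}f_1(h)\cdots f_r(h)\,dh. \]
For $r=2$, it is nonzero exactly when $\pi_2=\pi_1^\vee$. For $r=3$, the answer was conjectured by Jacquet and proved in \cite{HK}.

\begin{Thm}[Harris--Kudla]
For $r=3$, the form $\mathcal P$ is nonzero if and only if invariant trilinear forms exist at every place and $L(1/2,\pi_1\times\pi_2\times\pi_3)\neq0$.
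\end{Thm}

A closely related period lives on $GL_2(D)$. Let $\pi$ be a cuspidal representation of this group with central character $\mu^2$. The Shalika coefficient of $f\in\pi$ is the function
\[ f_\psi(h)=\mu(\N h)^{-1}\int_{D\backslash D_\A} f\left(\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}h&0\\0&h\end{pmatrix}\right)\psi(-\operatorname{Tr}x)\,dx \]
on $[PD^\times]$, and the Shalika period is its integral. The two settings are linked by Prasad's observation that the local Shalika module of a principal series is the tensor product of its two inducing representations (see \cite[Prop.~7.1]{GT}). The following is proved in \cite{GT}.

\begin{Thm}[Gan--Takeda]
Suppose that $D$ splits at infinity and that the Jacquet--Langlands lift $JL(\pi)$ is cuspidal. Then the Shalika period is nonzero on $\pi$ if and only if $L^S(s,\pi,\bigwedge^2\otimes\mu^{-1})$ has a pole at $s=1$ and no $\pi_v$, $v\in\Sigma_D$, is induced from two representations of $D_v^\times$ with central character $\mu_v$.
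\end{Thm}

In both theorems the local spaces of invariant forms have dimension at most one, and their nonvanishing does not force the global period to be nonzero. One would like to know whether this failure is peculiar to multiplicity one. The first cases to test are obtained by adding a fourth factor to $\mathcal P$, or by shrinking $D^\times$ to the torus of a quadratic subfield $E\subset D$:
\[ \mathcal S_E: f\longmapsto\int_{E^\times\A^\times\backslash\A_E^\times}f_\psi(t)\,dt. \]
No Euler product is available for these periods. Our main theorem says that they obey a Hasse principle.

\begin{Thm}\label{T:main}
(i) Let $r\geq4$. Assume that $\omega_1\omega_2$ is the square of a Hecke character and that $\pi_1$ and $\pi_3$ are not dihedral. Then the following are equivalent.
\begin{enumerate}
\item[(A)] $\mathcal P$ is nonzero on $\pi_1\otimes\cdots\otimes\pi_r$.
\item[(B)] $\Hom_{D_v^\times}(\pi_{1,v}\otimes\cdots\otimes\pi_{r,v},\C)\neq0$ for every $v\in\Sigma_D$.
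\end{enumerate}
\vskip 5pt

\noindent (ii) Let $\pi$ be a cuspidal representation of $GL_2(D)$ with central character $\mu^2$. Assume that $JL(\pi)$ is cuspidal, is not a twist of its contragredient, and has cuspidal exterior square. Then for each quadratic field $E\subset D$ the following are equivalent.
\begin{enumerate}
\item[(C)] $\mathcal S_E$ is nonzero on $\pi$.
\item[(D)] For every $v\in\Sigma_D$, $\pi_v$ has a nonzero (continuous) linear form with the same equivariance as $\mathcal S_E$.
\end{enumerate}
\end{Thm}

We assume nothing about the archimedean places or about temperedness. Here is a special case of (i).

\begin{Cor}
Let $\pi$ and $\sigma$ be infinite dimensional irreducible automorphic representations of $PD^\times$, with $\pi$ not dihedral. Then $\sigma$ lies in the closed span of the products $f_1f_2f_3$, $f_i\in\pi$, if and only if $\sigma_v\subset\pi_v^{\otimes3}$ for all $v\in\Sigma_D$.
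\end{Cor}

For $r=4$, condition (A) says that the spans of $\pi_1\pi_2$ and $\pi_3\pi_4$ share a constituent. Thus one must in general make two triple product $L$-values nonzero at once, while keeping all their local root numbers equal to $\epsilon(D_v)$. To state the result which achieves this, let $M$ and $N$ be an orthogonal and a symplectic local Langlands parameter, and put
\[ s(M,N)=\epsilon(1/2,M\otimes N)\cdot\det M(-1)^{\dim N/2}\in\{\pm1\}. \]
We identify representations of $GL_n(F_v)$ with their parameters.

\begin{Thm}\label{T:L}
Let $\Xi=\Xi_1\boxplus\cdots\boxplus\Xi_k$ be a sum of distinct cuspidal representations of orthogonal type, of total degree $8$. Let $\E$ be the set of its partial sums which have even degree and trivial central character. Let $\Sigma$ be a finite set of places, and for $v\in\Sigma$ let $\rho_v^0$ be a discrete series representation of $PGL_2(F_v)$. Suppose that
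\begin{enumerate}[(a)]
\item $s(\Xi_v,\rho_v^0)=1$ for all $v\in\Sigma$;
\item $\prod_{v\in\Sigma}s(J_v,\rho_v^0)=1$ for all $J\in\E$;
\item $s(J_v,\rho_v^0)=-1$ for some $J\in\E$ and some $v\in\Sigma$.
\end{enumerate}
Then there is a cuspidal representation $\rho$ of $PGL_2(\A)$ such that $L(1/2,\Xi\times\rho)\neq0$, such that $s(\Xi_v,\rho_v)=1$ for all $v$, and such that for $J\in\E$,
\[ s(J_v,\rho_v)=\begin{cases}s(J_v,\rho_v^0)&\text{if }v\in\Sigma,\\ 1&\text{if }v\notin\Sigma.\end{cases} \]
\end{Thm}

Our method is to encode $\Xi$ and the signs in a cuspidal representation $\xi$ of $SO_8$, and to show that $\xi$ has a nonzero subregular Fourier coefficient. By (c), $\xi$ is not generic, so there is no Whittaker coefficient to start from. We obtain one on a subgroup instead. The restriction of $\xi$ to $SO_7$ is shown to contain a cuspidal representation which is generic at every place, and Arthur's multiplicity formula makes that representation globally generic. A Fourier expansion then leads to the subregular coefficient.

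Several of these ideas have precedents. Saha and Schmidt \cite{SS}, and Jiang and Zhang \cite{JZ2}, deduced simultaneous nonvanishing of character twists from Fourier coefficients of endoscopic lifts. The control of local components under restriction comes from \cite{BS}, \cite{HL} and \cite{P2}, and the exchange of roots from \cite{GRS}. The closest nonvanishing theorems we know are analytic. Blomer, Li and Miller \cite{BLM} treat a single $GL_4\times GL_2$ $L$-function. Jana and Nunes \cite{JN} and Yang \cite{Y} treat pairs on $GL_{n+1}\times GL_n$ and $GL_n\times GL_{n-1}$. None of these covers two triple products.

Finally, we indicate the limits of the result. We use Arthur's classification \cite{A}, and so inherit its dependence on the stabilization of the twisted trace formula. The condition on $\omega_1\omega_2$ is needed because that classification covers $SO_8$ but not $GSpin_8$. The dihedral cases are excluded because they can enlarge $\E$, so that (b) no longer follows from the evenness of $|\Sigma_D|$. We have not been able to treat division algebras of degree greater than two.

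\section{\bf Packets and Bessel Periods}\label{S:back}

This section fixes notation and states the results that we quote.

Let $V$ be a quadratic space of even dimension. Let $e_1,\dots,e_\ell$ and $f_1,\dots,f_\ell$ be dual bases of two isotropic subspaces, and let $V_\ell$ be the orthogonal complement of their span. Let $N_\ell\subset SO(V)$ be the unipotent radical of the stabilizer of the flag defined by $e_1,\dots,e_\ell$. For $y\in V_\ell$ and an automorphic form $\phi$, put
\[ B_{\ell,y}\phi(g)=\int_{[N_\ell]}\phi(ng)\,\psi^{-1}\Big(\sum_{i<\ell}(ne_{i+1},f_i)+(ny,f_\ell)\Big)\,dn. \]
If $y$ is anisotropic and $W=y^\perp\cap V_\ell$, this restricts to a function on $[SO(W)]$. Its pairing with a cusp form on $SO(W)$ is a {\em Bessel period of depth $\ell$}. Depth $0$ means plain restriction. Local Bessel functionals are the linear forms with the corresponding equivariance. At archimedean places we work with smooth vectors.

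The sign $s(M,N)$ is multiplicative in each variable, and
\begin{equation}\label{E:triv}
s(M,N)=1\quad\text{if $\dim M$ is even and $M$ or $N$ has the form $P\oplus P^\vee$.}
\end{equation}

All the $L$-packets we use come from unitary generic representations of general linear groups, so they are generic packets. A member $\xi$ of the Vogan packet of an even orthogonal parameter $M$ is labelled by a character $\chi_\xi$ of the component group. We regard $\chi_\xi$ as a function on the even dimensional orthogonal summands of $M$. Likewise, for an odd orthogonal group with symplectic parameter $N$, the label $\chi_\sigma$ is a function on the symplectic summands of $N$. In the even case, representations are labelled only up to conjugation by $O(V)$. This is harmless, because the element which is $-1$ on $W$ and $1$ on $W^\perp$ preserves all Bessel data. We need two standard facts.

\vskip 5pt
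\noindent (P1) A representation which is generic for the normalizing Whittaker datum has trivial label. In the even case, a change of datum multiplies the labels by $M'\mapsto\det M'(c)$ for some $c\in F_v^\times$. In the odd case, $\chi_\sigma(N)=1$ on the split group, and $\chi_\sigma(N)=-1$ on the anisotropic $SO_3$. See \cite{GGP} and \cite{At}.

\vskip 5pt
\noindent (P2) At a finite place, define the semisimple parameter by evaluating each $SL_2$-factor at $\operatorname{diag}(|w|^{1/2},|w|^{-1/2})$. It is compatible with parabolic induction, and every member of an Arthur packet has the semisimple parameter of the Arthur parameter. See \cite{M2} and \cite{X}.

\begin{Thm}[Local Gross--Prasad; \cite{MW}, \cite{CL}, \cite{C}]\label{T:GP}
Let $M$ and $N$ be generic parameters for $SO(V)$ and $SO(W)$. Among the members $(\xi,\sigma)$ of their Vogan packets on the relevant pure inner forms, exactly one has a nonzero Bessel functional. For the Whittaker datum attached to the pair in \cite{GGP}, its labels are
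\[ \chi_\xi(M')=s(M',N),\qquad \chi_\sigma(N')=s(M,N'). \]
\end{Thm}

A global Arthur parameter is called generic if its $SL_2$-factor is trivial.

\begin{Thm}[\cite{A}, \cite{CZ}, \cite{GRS}]\label{T:A}
(i) If a cuspidal representation of an even or a split odd special orthogonal group has a generic parameter, its local components lie in the $L$-packets of the localizations.

\noindent (ii) Let $SO(V)$ be quasi-split with a global Whittaker datum, and let $\Xi$ be a generic discrete parameter for it. Choose members $\xi_v$ of the local packets of $SO(V_v)$, almost all with trivial label. If $\prod_v\chi_{\xi_v}(J_v)=1$ for every partial sum $J$ of even degree, then the class of $\otimes_v\xi_v$ occurs in the cuspidal spectrum, with total multiplicity $1$ or $2$.

\noindent (iii) A cuspidal representation of a split odd special orthogonal group with generic parameter and trivial local labels has multiplicity one in the discrete spectrum and is globally generic.
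\end{Thm}

In (ii), Arthur's formula gives a discrete representation. It is cuspidal because a residual representation has a non-unitary isobaric transfer. In (iii), automorphic descent gives a globally generic representation with the same parameter. By (P1) and multiplicity one, it is the given one.

\begin{Thm}[{\cite[Prop.~2.2 and Thm.~5.7]{JZ1}}]\label{T:JZ}
Let $\xi$ be a cuspidal representation of $SO(V)$.

\noindent (i) At the largest depth for which $B_{\ell,y}\xi\neq0$ for some anisotropic $y$, the functions $B_{\ell,y}\phi$ are cuspidal on $SO(W)$.

\noindent (ii) If $\xi$ has a nonzero Bessel period against a cuspidal representation $\rho$ of $SO(W)$, and both have generic parameters, then $L(1/2,\xi\times\rho)\neq0$.
\end{Thm}

Lastly we recall the two periods on $PD^\times$ that we shall use. If $\omega_1\omega_2=1$, let $\overline{\pi_1\pi_2}$ be the closed span of the products $f_1f_2$ in $L^2([PD^\times])$, and let $\Phi=JL(\pi_1)\boxtimes JL(\pi_2)$ be the representation of $GL_4$ constructed in \cite{R}. Let $\eta$ be the quadratic character of $E$.

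\begin{Thm}\label{T:HK}
(i) {\rm (\cite{P1}, \cite{P2}, \cite{Lo}, \cite{HK})} For $v\in\Sigma_D$, an irreducible representation $\tau_v$ of $PD_v^\times$ occurs in $\pi_{1,v}\otimes\pi_{2,v}$ if and only if $s(\Phi_v,JL(\tau_v))=-1$. A cuspidal representation $\rho$ of $PGL_2$ is the Jacquet--Langlands lift of a constituent of $\overline{\pi_1\pi_2}$ if and only if $L(1/2,\Phi\times\rho)\neq0$ and $s(\Phi_v,\rho_v)=\epsilon(D_v)$ for all $v$.

\noindent (ii) {\rm (\cite{T}, \cite{Sa}, \cite{W1})} For $v\in\Sigma_D$, $\tau_v$ has a nonzero $E_v^\times$-invariant form if and only if $s(1\oplus\eta_v,JL(\tau_v))=-1$. If $L(1/2,\rho)L(1/2,\rho\otimes\eta)\neq0$ and $s(1\oplus\eta_v,\rho_v)=\epsilon(D_v)$ for all $v$, then $\rho$ transfers to $PD^\times$, and the transfer has nonzero period over $E^\times\A^\times\backslash\A_E^\times$.
\end{Thm}

\section{\bf Restriction to $SO_7$}\label{S:res}

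In this section and the next, we keep the hypotheses of Theorem \ref{T:L}. Let $V'$ be a split quadratic space of dimension $7$, and choose $V=V'\oplus Fz$ with discriminant character $\det\Xi$. Here $\det$ denotes the central character. Put
\[ G=SO(V),\qquad H=SO(V'), \]
and use the Whittaker datum of $G$ attached to the pair $(V,V')$. We first construct $\xi$.

\begin{Lem}\label{L:xi}
There is a finite place $w\notin\Sigma$ with the following property. Let $\rho_w^0$ be the Steinberg representation, and let $\rho_v^0$ have parameter $1\oplus1$ for $v\notin\Sigma\cup\{w\}$. Then:
\begin{enumerate}[(i)]
\item $s(\Xi_v,\rho_v^0)=1$ for all $v$, and $s(J_v,\rho_v^0)=1$ for $v\notin\Sigma$ and $J\in\E$;
\item there is a cuspidal representation $\xi$ of $G$ with parameter $\Xi$ and labels $\chi_{\xi_v}(M)=s(M,\rho_v^0)$;
\item $\xi$ is not generic for any Whittaker datum.
\end{enumerate}
\end{Lem}

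\begin{proof}
The partial sums of even degree form a group under symmetric difference, and
\[ \varepsilon(J)=\prod_{v\in\Sigma}s(J_v,\rho_v^0) \]
is a character of this group. By (b), it factors through the homomorphism $J\mapsto\det J$. By Chebotarev's theorem there is a finite place $w\notin\Sigma$, unramified for $\Xi$, with $\varepsilon(J)=\det J(\varpi_w)$ for all $J$. Since $J_w$ is unramified of even dimension,
\[ s(J_w,\rho_w^0)=\det(-\mathrm{Frob}_w\mid J_w)=\varepsilon(J). \]
Together with (a), (b) and \eqref{E:triv}, this gives (i). It also gives $\prod_vs(J_v,\rho_v^0)=1$ for every $J$ of even degree.

Apply Theorem \ref{T:GP} to $\Xi_v$ and $1^{\oplus4}\oplus\rho_v^0$. By (i), the label on the odd side is trivial, so the distinguished pair lives on $G(F_v)\times H(F_v)$. Its first member has the label required in (ii). Now Theorem \ref{T:A}(ii) gives $\xi$.

Finally, by (c) some label takes the value $-1$ on a summand of trivial determinant. By (P1), this remains so for every Whittaker datum, which proves (iii).
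\end{proof}

The following proposition is the heart of the paper.

\begin{Prop}\label{P:res}
There is a form $\phi\in\xi$ whose restriction to $H(\A)$ has a nonzero Whittaker coefficient.
\end{Prop}

\begin{proof}
Choose a finite place $u\notin\Sigma\cup\{w\}$ at which $\Xi$ is unramified. Let $S$ be a finite set containing $\Sigma$, $w$, $u$ and the archimedean places, outside which all the data are unramified. Let $T$ be the infinite set of $v\notin S$ with $\det\Xi_v=1$. We choose a nonzero vector $\phi=\otimes\phi_v$, spherical outside $S$ and arbitrary at the complex places, as follows.

\vskip 5pt
\noindent{\bf The place $u$.} Let $N_u$ be an irreducible symplectic representation of the Weil group, induced from a tame character of the unramified extension of degree $6$. (Take a character of order $q_u^3+1$ on the units, with value $-1$ at $\varpi_u$.) Its Artin conductor is $6$. Hence $s(M,N_u)=\det M(\varpi_u)^6=1$ for every unramified orthogonal $M$ of even dimension. By Theorem \ref{T:GP}, the generic supercuspidal representation $\sigma_u^0$ with parameter $N_u$ is a quotient of $\xi_u|_{H(F_u)}$, and therefore a direct summand. Take $\phi_u\neq0$ in this summand.

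\vskip 5pt
\noindent{\bf The other finite places of $S$.} Choose a unitary character $\lambda$ of $F_v^\times$ with $\lambda^2$ ramified. Let $\sigma_v^0$ be the generic representation of $H(F_v)$ with parameter
\[ \lambda\oplus\lambda\oplus\rho_v^0\oplus\lambda^{-1}\oplus\lambda^{-1}. \]
By \eqref{E:triv}, Lemma \ref{L:xi} and Theorem \ref{T:GP}, it is a quotient of $\xi_v$. So $\xi_v|_{H(F_v)}$ has a nonzero summand in the Bernstein component of $\sigma_v^0$. Take $\phi_v\neq0$ in this summand.

\vskip 5pt
\noindent{\bf The real places.} Let $\sigma_v^0$ be the generic representation with parameter $1^{\oplus4}\oplus\rho_v^0$. As before, there is a nonzero continuous $H(F_v)$-map $p:\xi_v\to\sigma_v^0$. In the standard coordinates on infinitesimal characters, put
\[ m(t_1,t_2,t_3)=e^{t_1^2+t_2^2+t_3^2}\sum_{i<j}\cos(\pi t_i)\cos(\pi t_j). \]
This function is entire, Weyl invariant and rapidly decreasing on vertical strips. We use Delorme's multiplier theorem, in the form given in \cite[\S1.3 and Appendix]{BLZZ}. It attaches to such an $m$ and any bi-$K$-finite $\alpha\in C_c^\infty(H(F_v))$ a Schwartz function $m\star\alpha$, which acts on each irreducible representation of infinitesimal character $t$ as $m(t)\alpha$.

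The infinitesimal character of $\sigma_v^0$ is $(0,0,t_3)$, where $t_3=0$ or $t_3\in\frac12+\Z$, and $m$ does not vanish there. Choose $\alpha$ and $\phi_v'\in\xi_v$ with $\sigma_v^0(\alpha)p(\phi_v')\neq0$, and put $\phi_v=\xi_v(m\star\alpha)\phi_v'$. Then $p(\phi_v)\neq0$, so $\phi_v\neq0$.

\vskip 5pt
Next we make the restriction nonzero. The spinor norm is surjective on $H(\A)$, so strong approximation for $Spin(V)$ shows that $G(F)H(\A)G(\A_T)$ is dense in $G(\A)$. After translating $\phi$ by an element of $G(\A_T)$, we may therefore assume that $\phi|_H\neq0$. This changes $\phi_v$ only for $v\in T$.

The function $\phi|_H$ is bounded, and it is cuspidal by the choice of $\phi_u$. Let $\sigma$ be an irreducible cuspidal representation of $H$ on which it has nonzero projection. Then $\sigma_u\cong\sigma_u^0$. Since $N_u$ is irreducible, (P2) shows that the parameter of $\sigma$ is a cuspidal representation of $GL_6$, and in particular is generic. Let $N_v$ be its localization. We claim that $\chi_{\sigma_v}=1$ for every $v$.

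If $v\in T$, then $\Xi_v$ is unramified with trivial determinant, so it has the form $P\oplus P^\vee$. Since $\sigma_v$ is a quotient of $\xi_v$, the claim follows from Theorem \ref{T:GP} and \eqref{E:triv}.

If $v\notin T$, we show that $N_v$ has at most one irreducible symplectic summand, counted with multiplicity. The claim then follows from $\chi_{\sigma_v}(N_v)=1$.
\begin{itemize}
\item If $v\notin S\cup T$, then $\sigma_v$ is spherical and $N_v$ is a sum of characters. The latter also holds for complex $v$. For $v=u$, $N_v$ is irreducible.
\item Let $v\neq u$ be a finite place in $S$. Then $\sigma_v$ lies in the Bernstein component of $\sigma_v^0$. By (P2), its semisimple parameter contains four unramified twists of $\lambda^{\pm1}$. These cannot come from a self-dual irreducible summand of $N_v$, because $\lambda^2$ is ramified. Only two dimensions remain.
\item Let $v$ be real. The choice of $\phi_v$ forces $m(t)\neq0$, where $t$ is the infinitesimal character of $\sigma_v$. Each irreducible symplectic summand of $N_v$ contributes a coordinate in $\frac12+\Z$, and $m$ vanishes as soon as there are two such coordinates.
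\end{itemize}
This proves the claim.

By Theorem \ref{T:A}(iii), $\sigma$ is globally generic and has multiplicity one. So it is contained in the closed span of the $H(\A)$-translates of $\phi|_H$. If all these translates had zero Whittaker coefficient, that span would be orthogonal to every Whittaker--Poincar\'e series, and so would $\sigma$. This contradicts the genericity of $\sigma$.
\end{proof}

\section{\bf From Whittaker Coefficients to Bessel Periods}\label{S:four}

In this section we convert the coefficient found above into a Bessel period of depth $2$, and so prove Theorem \ref{T:L}.

Identify $\mathfrak{so}(V)$ with $\bigwedge^2V$ by $(a\wedge b)x=(b,x)a-(a,x)b$. Let $\fc$ be the Lie algebra of a unipotent $F$-subgroup, and let $l$ be a linear form on $\fc/[\fc,\fc]$. We say that $\xi$ {\em supports} $(\fc,l)$ if
\[ \phi\longmapsto\int_{[\exp\fc]}\phi(n)\,\psi^{-1}(l(\log n))\,dn \]
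is nonzero on $\xi$. This property is preserved by rational conjugation and by restriction to subalgebras. Suppose moreover that a nilpotent element $Y$ normalizes $\fc$ and that $l([Y,\fc])=0$. Then Fourier expansion shows that $\xi$ supports some extension of $l$ to $\fc+FY$. We call this {\em expanding along $Y$}.

\begin{Lem}\label{L:four}
For a suitable isotropic flag, $B_{2,y}\xi\neq0$ for some nonzero $y\in V_2$ which is orthogonal to a nonzero isotropic vector of $V_2$.
\end{Lem}

\begin{proof}
Choose a Witt basis $e_1,e_2,e_3,y_0,f_3,f_2,f_1$ of $V'$. Let $U$ be the corresponding maximal unipotent subgroup of $H$, with the character
\[ \psi_U(n)=\psi\big((ne_2,f_1)+(ne_3,f_2)+(ny_0,f_3)\big). \]
Put $U_j=U\cap SO(V_j)$. For $y\in V_j$ fixed by $U_j$, consider the linear form
\[ I_j(y):\phi\longmapsto\int_{[U_j]}B_{j,y}\phi(n)\,\psi_U^{-1}(n)\,dn. \]
Let $I_0$ be the Whittaker coefficient of $\phi|_H$. Fourier expansion on the abelian groups $\exp(e_1\wedge V_1)$ and $\exp(e_2\wedge V_2)$ gives
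\[ I_0=\sum_{x\in F}I_1(e_2+xz),\qquad I_1(e_2)=\sum_{x\in F}I_2(e_3+xz). \]
By Proposition \ref{P:res}, $I_0\neq0$. If $I_1(e_2)\neq0$ we are done, since $e_3+xz$ is orthogonal to $e_3$. So we may assume that $I_1(y_1)\neq0$, where $y_1=e_2+xz$ with $x\neq0$.

The vector $y_1$ is anisotropic. Replace $f_2$ by the isotropic vector in $f_2+Fz+Fe_2$ which is orthogonal to $y_1$. With $X=\langle e_1,e_2,e_3\rangle$, we obtain a new Witt decomposition
\[ V=X\oplus\langle y_1,y_0\rangle\oplus\langle f_3,f_2,f_1\rangle,\qquad (y_1,y_0)=0. \]
Omit $e_1\wedge f_2$ from the Lie algebra of $N_1U_1$. Then $\xi$ supports $(\fc_0,l)$, where
\[ \fc_0=e_1\wedge\langle e_2,e_3,y_1,y_0,f_3\rangle+e_2\wedge\langle e_3,y_0,f_3\rangle+F\,e_3\wedge y_0. \]
On these basis vectors, $l$ vanishes except for
\[ l(e_1\wedge y_1)=(y_1,y_1),\qquad l(e_2\wedge f_3)=1,\qquad l(e_3\wedge y_0)=(y_0,y_0). \]

We have $[e_2\wedge y_1,\fc_0]=F\,e_1\wedge e_2$, so we may expand along $e_2\wedge y_1$. The element $\exp(t\,e_1\wedge f_2)$ sends $e_2$ to $e_2+te_1$ and fixes $e_1,e_3,y_1,y_0,f_3$. It therefore normalizes the enlarged algebra, and changes $l$ only by adding $t(y_1,y_1)$ to $l(e_2\wedge y_1)$. Hence we may assume that $l(e_2\wedge y_1)=0$.

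Now restrict to the subalgebra
\[ \fc_1={\textstyle\bigwedge^2}X+X\wedge y_0+e_2\wedge\langle y_1,f_3\rangle. \]
Since $[e_2\wedge f_1,\fc_1]=e_2\wedge\langle e_3,y_0\rangle$ lies in the kernel of $l$, we may expand along $e_2\wedge f_1$. Put $c=l(e_2\wedge f_1)$ and $e'=e_3+ce_1$. The resulting form satisfies
\begin{align*}
l(e_2\wedge a)&=(a,e')\quad\text{for }a\in\langle e_1,e_3,y_1,y_0,f_3,f_1\rangle,\\
l(e'\wedge e_1)&=0,\qquad l(e'\wedge y_0)=(y_0,y_0).
\end{align*}
Consider the flag defined by $e_2,e'$, with dual vectors $f_2,f_3$. For this flag, $V_2=\langle e_1,y_1,y_0,f_1-cf_3\rangle$. The first line above is the character defining $B_{1,e'}$. The second line prescribes a character on part of the abelian algebra $e'\wedge V_2$. Expanding along the rest of that algebra, we find that $B_{2,y}\xi\neq0$ for some $y\in V_2$ with $(y,e_1)=0$ and $(y,y_0)\neq0$.
\end{proof}

\begin{Prop}\label{P:bessel}
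The representation $\xi$ has a nonzero Bessel period of depth $2$ against a cuspidal representation $\rho$ of a split group $SO(W)\cong PGL_2$. This $\rho$ satisfies the conclusions of Theorem \ref{T:L}.
\end{Prop}

\begin{proof}
We first note that $B_{3,x}\xi=0$ for all $x\in V_3$. If $x$ is anisotropic, this is a Whittaker coefficient, and Lemma \ref{L:xi}(iii) applies. Otherwise $\langle e_1,e_2,e_3,x\rangle$ is isotropic. The unipotent radical of its stabilizer lies in $N_3$ and the character is trivial on it, so the coefficient vanishes by cuspidality.

Take $y$ as in Lemma \ref{L:four}. If $y$ were isotropic, we could take $e_3=y$ and write $B_{2,y}=\sum_xB_{3,x}$, which is zero on $\xi$. So $y$ is anisotropic. The space $W=y^\perp\cap V_2$ contains an isotropic vector and is therefore split. By Theorem \ref{T:JZ}(i), $B_{2,y}\xi$ gives a nonzero space of bounded cuspidal functions on $SO(W)$. It pairs nontrivially with some cuspidal representation $\rho$.

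Theorem \ref{T:JZ}(ii) gives $L(1/2,\Xi\times\rho)\neq0$. Each pair $(\xi_v,\rho_v)$ has a nonzero Bessel functional, so Theorem \ref{T:GP} applies to it. Since $W$ is split, we get $s(\Xi_v,\rho_v)=1$. The Whittaker data attached to $(V,W)$ and $(V,V')$ may differ, but by (P1) this does not affect summands of trivial determinant. Hence
\[ s(J_v,\rho_v)=\chi_{\xi_v}(J_v)=s(J_v,\rho_v^0)\qquad(J\in\E), \]
and Lemma \ref{L:xi}(i) finishes the proof.
\end{proof}

\section{\bf The Implication (B) $\Longrightarrow$ (A)}

It is clear that (A) implies (B). In this section we prove the converse, beginning with the essential case.

\begin{Prop}\label{P:four}
Condition (B) implies (A) when $r=4$.
\end{Prop}

\begin{proof}
Write $\omega_1\omega_2=\kappa^2$. Twisting $\pi_1$ by $\kappa^{-1}$ and $\pi_3$ by $\kappa$ changes neither condition, so we may assume that $\omega_1\omega_2=\omega_3\omega_4=1$. Every irreducible automorphic representation of $PD^\times$ is self-dual and has multiplicity one. It is therefore enough to find a common constituent of $\overline{\pi_1\pi_2}$ and $\overline{\pi_3\pi_4}$. Put
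\[ \Phi_1=JL(\pi_1)\boxtimes JL(\pi_2),\qquad\Phi_2=JL(\pi_3)\boxtimes JL(\pi_4). \]
Since $\pi_1$ is not dihedral, $\Ad\pi_1$ is cuspidal. We have
\[ L^S(s,\Phi_1\times\Phi_1)=L^S\big(s,(1\boxplus\Ad\pi_1)\times(1\boxplus\Ad\pi_2)\big), \]
and $\bigwedge^2\Phi_1=\Ad\pi_1\boxplus\Ad\pi_2$. So $\Phi_1$ is cuspidal of orthogonal type unless $\Ad\pi_1\cong\Ad\pi_2$. In the latter case, \cite{R} gives $\pi_2=\pi_1^\vee\otimes\nu_1$ with $\nu_1^2=1$, and
\[ \Phi_1=\nu_1\boxplus(\Ad\pi_1\otimes\nu_1). \]
The same alternative holds for $\Phi_2$, with a character $\nu_2$. There are three cases.

\vskip 5pt
\noindent{\bf Case 1: neither $\Phi_i$ is cuspidal, and $\nu_1=\nu_2$.} The character $\nu_1\circ\N$ is a common constituent.

\vskip 5pt
\noindent{\bf Case 2: $\Phi_1\cong\Phi_2$ is cuspidal.} The nonzero space $\overline{\pi_1\pi_2}$ contains no character. By Theorem \ref{T:HK}(i), all its constituents lie in $\overline{\pi_3\pi_4}$.

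\vskip 5pt
\noindent{\bf Case 3: all other cases.} The sum $\Xi=\Phi_1\boxplus\Phi_2$ is multiplicity free. A partial sum of even degree which contains just one of two summands of $\Phi_1$ also contains just one of two summands of $\Phi_2$, and conversely. Its central character is then $\nu_1\nu_2\neq1$. Hence $\E=\{0,\Phi_1,\Phi_2,\Xi\}$.

For $v\in\Sigma_D$, the group $PD_v^\times$ is compact and its irreducible representations are self-dual. By (B), some irreducible $\tau_v$ occurs in both $\pi_{1,v}\otimes\pi_{2,v}$ and $\pi_{3,v}\otimes\pi_{4,v}$. Put $\rho_v^0=JL(\tau_v)$. Theorem \ref{T:HK}(i) gives
\[ s(\Phi_{1,v},\rho_v^0)=s(\Phi_{2,v},\rho_v^0)=-1. \]
As $\Sigma_D$ is nonempty and has even cardinality, hypotheses (a)--(c) of Theorem \ref{T:L} hold with $\Sigma=\Sigma_D$. We obtain a cuspidal $\rho$ with
\[ L(1/2,\Phi_i\times\rho)\neq0\quad\text{and}\quad s(\Phi_{i,v},\rho_v)=\epsilon(D_v) \]
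for $i=1,2$ and all $v$. By Theorem \ref{T:HK}(i), its transfer to $PD^\times$ is a common constituent.
\end{proof}

Now let $r\geq5$. For $v\in\Sigma_D$, condition (B) provides an irreducible summand $\tau_v$ of $\pi_{4,v}\otimes\cdots\otimes\pi_{r,v}$ such that $\pi_{1,v}\otimes\pi_{2,v}\otimes\pi_{3,v}\otimes\tau_v$ has a nonzero invariant form. Choose a finite place $u\notin\Sigma_D$ at which all the $\pi_i$ are unramified. By \cite{P1}, a principal series and two generic representations with compatible central characters always have an invariant trilinear form. Applying this repeatedly, we find a supercuspidal quotient $\tau_u$ of $\pi_{4,u}\otimes\cdots\otimes\pi_{r,u}$, and it is a direct summand.

Put $S=\Sigma_D\cup\{u\}$. Take a nonzero form in $\pi_4\boxtimes\cdots\boxtimes\pi_r$ whose component at each $v\in S$ lies in $\tau_v$. By weak approximation for $(D^\times)^{r-3}$, some translate of it by an element trivial at $S$ is nonzero on the diagonal. So $\overline{\pi_4\cdots\pi_r}$ contains an irreducible $\tau$ with the prescribed components at $S$, and $\tau$ is infinite dimensional. Proposition \ref{P:four}, applied to $\pi_1,\pi_2,\pi_3,\tau$, gives (A). This proves Theorem \ref{T:main}(i).

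\section{\bf The Implication (D) $\Longrightarrow$ (C)}

Again the other implication is clear. Here the nonvanishing of an $L$-value is not enough, since we do not assume the global Gross--Prasad conjecture for $SO_6\times SO_3$. Instead we transport the period of Proposition \ref{P:bessel} to $GL_2(D)$ by two theta lifts.

We recall the dictionary of \cite[\S2]{GT}. Let $\HH$ be the hyperbolic plane and $V_D=\HH\oplus(D,\N)$. Then $\pi\boxtimes\mu$ is a representation of
\[ GSO(V_D)\cong(GL_2(D)\times GL_1)/\{(t,t^{-2})\}. \]
The Shalika coefficient is its Bessel coefficient of depth $1$, with $SO(W)=PD^\times$. All anisotropic vectors $y\in D$ give conjugate coefficients under $GSO(V_D)(F)$.

We use the following facts about global theta lifts between $Sp_6$ and even orthogonal groups.

\vskip 5pt
\noindent (T1) Suppose that the partial standard $L$-function of a cuspidal representation of $O_8$ has a pole at $s=1$. Then some twist of it by a sign character has nonzero lift to $Sp_6$ \cite[Thm.~1.1]{GJS}. If the same pole occurs for a cuspidal representation of $Sp_6$, that representation has nonzero lift to $O(V_6)$ for some $6$-dimensional $V_6$ of trivial discriminant \cite[Thm.~7.2.5]{KR}.

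\vskip 5pt
\noindent (T2) The first nonzero lift of an irreducible cuspidal representation in a Witt tower is irreducible and cuspidal, and it lifts back to the original representation \cite{M1}.

\vskip 5pt
\noindent (T3) Let $\xi$ on $O(V)$ and $\Theta$ on $Sp_6$ be cuspidal lifts of each other. For $a\in F^\times$, let $FJ_a$ be the Fourier--Jacobi coefficient of type $(4,1^2)$ attached to $\langle a\rangle$; it is a function on $Mp_2$. Then, as a case of the transfer of periods of hook type \cite[\S5]{Wa}:
\begin{itemize}
\item If $V=\HH^2\oplus\langle a\rangle\oplus W$ and $\xi$ has a nonzero Bessel period of depth $2$ against a cuspidal $\rho$ on $SO(W)$, then $FJ_a(\Theta)$ pairs nontrivially with the lift of $\rho$ to $Mp_2$.
\item If $FJ_a(\Theta)$ pairs nontrivially with a cuspidal $\tilde\rho$ on $Mp_2$, then $V\cong\HH\oplus\langle a\rangle\oplus W'$, and $\xi$ has a nonzero Bessel period of depth $1$ against the lift of $\tilde\rho$ to $SO(W')$.
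\end{itemize}

Put $\Phi=\bigwedge^2JL(\pi)\otimes\mu^{-1}$ (see \cite{K}). This is the parameter of every constituent of the restriction of $\pi\boxtimes\mu$ to $SO(V_D)$. It is cuspidal of orthogonal type, with trivial central character.

\begin{Prop}\label{P:some}
Assume (D). Then there is a cuspidal representation $\pi'\boxtimes\mu'$ of $GSO(V_D)$ on which $\mathcal S_E$ is nonzero, and whose restriction to $SO(V_D)$ has parameter $\Phi\otimes\eta$.
\end{Prop}

\begin{proof}
Let $v\in\Sigma_D$. The local Shalika module of $\pi_v\boxtimes\mu_v$ is a representation of the compact group $PD_v^\times$. By (D), it has an irreducible summand $\tau_v$ with a nonzero $E_v^\times$-invariant form. Put $\rho_v^0=JL(\tau_v)$. Theorems \ref{T:GP}, \ref{T:A}(i) and \ref{T:HK}(ii) give
\[ s(\Phi_v,\rho_v^0)=s(1\oplus\eta_v,\rho_v^0)=-1. \]
Take $\Xi=\Phi\boxplus1\boxplus\eta$, so that $\E=\{0,\Phi\}$. The hypotheses of Theorem \ref{T:L} hold with $\Sigma=\Sigma_D$. Proposition \ref{P:bessel} gives $\xi$ and $\rho$ with a nonzero Bessel period, such that
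\begin{equation}\label{E:signs}
L(1/2,\rho)L(1/2,\rho\otimes\eta)\neq0,\qquad s(\Phi_v,\rho_v)=s(1\oplus\eta_v,\rho_v)=\epsilon(D_v)
\end{equation}
for all $v$. Replace $\xi$ by an irreducible cuspidal representation of $O(V)$ with the same parameter and nonzero period.

Since $1$ is a summand of $\Xi$, (T1) gives a nonzero lift $\Theta$ to $Sp_6$, after a sign twist which does not affect the period. By the unramified correspondence, $\Theta$ has parameter $(\Phi\otimes\eta)\boxplus1$. A nonzero lift to a lower step of the tower would give $\Xi$ a Satake eigenvalue of absolute value $q_v$, which is impossible. So $\Theta$ is irreducible and cuspidal. In the same way, $\Theta$ has an irreducible cuspidal lift $\xi'$ to some $O(V_6)$ of trivial discriminant, and $\xi'$ has parameter $\Phi\otimes\eta$.

Write $V=\HH^2\oplus\langle a\rangle\oplus W$. Apply the first part of (T3) to $(\xi,\Theta)$ and the second part to $(\xi',\Theta)$. We find that $V_6=\HH\oplus\langle a\rangle\oplus W'$, and that $\xi'$ has a nonzero Bessel period against the representation $\rho'$ obtained by lifting $\rho$ to $Mp_2$ and then to $SO(W')$. The discriminant characters of $W$ and $W'$ differ by $\eta$. By \cite{W2}, both lifts are cuspidal and $JL(\rho')=\rho\otimes\eta$.

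The space $V_6$ is similar to $V_{D'}$ for a quaternion algebra $D'$ with $PD'^\times=SO(W')$. Theorem \ref{T:GP} and \eqref{E:signs} give
\[ \epsilon(D_v')=s(\Phi_v\otimes\eta_v,\rho_v\otimes\eta_v)=s(\Phi_v,\rho_v)=\epsilon(D_v), \]
so $D'\cong D$. By \eqref{E:signs} and Theorem \ref{T:HK}(ii), $\rho'$ has nonzero toric period for $E$.

By multiplicity one, $\rho'$ lies in the $L^2$-closure of the space of Shalika coefficients of $\xi'$. The toric period becomes $L^2$-continuous after composition with convolution by a test function. So it cannot vanish on all these coefficients, and $\mathcal S_E\neq0$ on $\xi'$. Finally, the cusp forms on $SO(V_D)$ are spanned by restrictions of cuspidal representations of $GSO(V_D)$ \cite[Ch.~4]{HS}. One of these has the required properties.
\end{proof}

It remains to compare $\pi'$ with $\pi$.

\begin{Lem}\label{L:fibre}
Up to twisting by a character of the similitude factor and conjugation by $O(V_D)(F)$, we have $\pi'\boxtimes\mu'=\pi\boxtimes\mu\eta$.
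\end{Lem}

\begin{proof}
The lift $JL(\pi')$ is cuspidal, since otherwise its exterior square would have a Satake eigenvalue of absolute value $q_v$. On the split group $GSO_6$, consider
\[ \Pi_1=JL(\pi)\boxtimes\mu\eta,\qquad\Pi_2=\Pi_1^\vartheta,\qquad\Pi_3=JL(\pi')\boxtimes\mu', \]
where $\vartheta$ is the outer automorphism coming from $O_6$. Fix a Whittaker datum of $SO_6$. The restriction of each $\Pi_i$ contains an irreducible cuspidal representation $\sigma_i$ which is generic for this datum. All three have parameter $\Phi\otimes\eta$ and trivial labels. By the multiplicity bound in Theorem \ref{T:A}(ii), they are not pairwise orthogonal.

Two cuspidal representations of $GSO_6$ whose restrictions to $SO_6$ are not orthogonal are twists of each other. Indeed, their central characters agree on $\{\pm1\}(\A)$, so they can be made equal by a twist, and one then takes a Fourier expansion on the compact group $\A^\times/F^\times\A^{\times2}$. Now $\Pi_1$ and $\Pi_2$ are not twists of each other, because $JL(\pi)$ is not a twist of its contragredient. Hence $\Pi_3$ is a twist of $\Pi_1$ or of $\Pi_2$. The lemma follows from strong multiplicity one for $GL_2(D)$ \cite{BR}.
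\end{proof}

Twisting does not change the restriction to $SO(V_D)$. The outer conjugation can be realized by the element which is $-1$ on $W$ and $1$ on $W^\perp$, and this element preserves $\mathcal S_E$. So Proposition \ref{P:some} and Lemma \ref{L:fibre} show that $\mathcal S_E$ is nonzero on $\pi\boxtimes\mu\eta$. Since $\eta$ is trivial on norms from $E$, the characters $\mu\eta$ and $\mu$ define the same period on $\pi$. This proves (C), and completes the proof of Theorem \ref{T:main}.

\begin{thebibliography}{BLZZ}

\bibitem[A]{A} J. Arthur, {\em The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloquium Publications 61 (2013).

\bibitem[At]{At} H. Atobe, {\em On the uniqueness of generic representations in an $L$-packet}, IMRN (2017).

\bibitem[BR]{BR} A. I. Badulescu and D. Renard, {\em Unitary dual of $GL(n)$ at archimedean places and global Jacquet--Langlands correspondence}, Compositio Math. 146 (2010).

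\bibitem[BLZZ]{BLZZ} R. Beuzart-Plessis, Y. Liu, W. Zhang and X. Zhu, {\em Isolation of cuspidal spectrum, with application to the Gan--Gross--Prasad conjecture}, Ann. of Math. 194 (2021).

\bibitem[BLM]{BLM} V. Blomer, X. Li and S. D. Miller, {\em A spectral reciprocity formula and non-vanishing for $L$-functions on $GL(4)\times GL(2)$}, J. Number Theory 205 (2019).

\bibitem[BS]{BS} M. Burger and P. Sarnak, {\em Ramanujan duals II}, Invent. Math. 106 (1991).

\bibitem[C]{C} C. Chen, {\em The local Gross--Prasad conjecture over archimedean local fields}, arXiv:2102.11404.

\bibitem[CL]{CL} C. Chen and Z. Luo, {\em The local Gross--Prasad conjecture over $\mathbb R$: epsilon dichotomy}, arXiv:2204.01212.

\bibitem[CZ]{CZ} R. Chen and J. Zou, {\em Arthur's multiplicity formula for even orthogonal groups and unitary groups}, arXiv:2103.07956.

\bibitem[GGP]{GGP} W. T. Gan, B. H. Gross and D. Prasad, {\em Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012).

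\bibitem[GT]{GT} W. T. Gan and S. Takeda, {\em On Shalika periods and a theorem of Jacquet--Martin}, Amer. J. Math. 132 (2010).

\bibitem[GJS]{GJS} D. Ginzburg, D. Jiang and D. Soudry, {\em Poles of $L$-functions and theta liftings for orthogonal groups}, J. Inst. Math. Jussieu 8 (2009).

\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis and D. Soudry, {\em The descent map from automorphic representations of $GL(n)$ to classical groups}, World Scientific (2011).

\bibitem[HK]{HK} M. Harris and S. Kudla, {\em On a conjecture of Jacquet}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press (2004).

\bibitem[HL]{HL} M. Harris and J.-S. Li, {\em A Lefschetz property for subvarieties of Shimura varieties}, J. Algebraic Geom. 7 (1998).

\bibitem[HS]{HS} K. Hiraga and H. Saito, {\em On $L$-packets for inner forms of $SL_n$}, Mem. Amer. Math. Soc. 215 (2012).

\bibitem[JN]{JN} S. Jana and R. Nunes, {\em Spectral reciprocity for $GL(n)$ and simultaneous non-vanishing of central $L$-values}, arXiv:2111.02297.

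\bibitem[JZ1]{JZ1} D. Jiang and L. Zhang, {\em Arthur parameters and cuspidal automorphic modules of classical groups}, Ann. of Math. 191 (2020).

\bibitem[JZ2]{JZ2} D. Jiang and L. Zhang, {\em On the non-vanishing of the central value of certain $L$-functions: unitary groups}, J. Eur. Math. Soc. 22 (2020).

\bibitem[K]{K} H. Kim, {\em Functoriality for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$}, J. Amer. Math. Soc. 16 (2003).

\bibitem[KR]{KR} S. Kudla and S. Rallis, {\em A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. 140 (1994).

\bibitem[Lo]{Lo} H. Y. Loke, {\em Trilinear forms of $\mathfrak{gl}_2$}, Pacific J. Math. 197 (2001).

\bibitem[M1]{M1} C. M\oe glin, {\em Non nullit\'e de certains rel\`evements par s\'eries th\^eta}, J. Lie Theory 7 (1997).

\bibitem[M2]{M2} C. M\oe glin, {\em Comparaison des param\`etres de Langlands et des exposants \`a l'int\'erieur d'un paquet de Langlands}, J. Lie Theory 19 (2009).

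\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, {\em La conjecture locale de Gross--Prasad pour les groupes sp\'eciaux orthogonaux: le cas g\'en\'eral}, Ast\'erisque 347 (2012).

\bibitem[P1]{P1} D. Prasad, {\em Trilinear forms for representations of $GL(2)$ and local $\epsilon$-factors}, Compositio Math. 75 (1990).

\bibitem[P2]{P2} D. Prasad, {\em Relating invariant linear form and local epsilon factors via global methods}, Duke Math. J. 138 (2007).

\bibitem[SS]{SS} A. Saha and R. Schmidt, {\em Yoshida lifts and simultaneous non-vanishing of dihedral twists of modular $L$-functions}, J. London Math. Soc. 88 (2013).

\bibitem[Sa]{Sa} H. Saito, {\em On Tunnell's formula for characters of $GL(2)$}, Compositio Math. 85 (1993).

\bibitem[T]{T} J. Tunnell, {\em Local $\epsilon$-factors and characters of $GL(2)$}, Amer. J. Math. 105 (1983).

\bibitem[W1]{W1} J.-L. Waldspurger, {\em Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. 54 (1985).

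\bibitem[W2]{W2} J.-L. Waldspurger, {\em Correspondances de Shimura et quaternions}, Forum Math. 3 (1991).

\bibitem[Wa]{Wa} B. P. J. Wang, {\em Global theta lifting and automorphic periods associated to nilpotent orbits}, arXiv:2311.14234.

\bibitem[X]{X} B. Xu, {\em On the cuspidal support of discrete series for $p$-adic quasisplit $Sp(N)$ and $SO(N)$}, Manuscripta Math. 154 (2017).

\bibitem[Y]{Y} L. Yang, {\em Relative trace formula and $L$-functions for $GL(n+1)\times GL(n)$}, arXiv:2303.02225.

\end{thebibliography}

\end{document}
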